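\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{url}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\Lor}{\mathrm{L}}
\newcommand{\Vo}{\mathrm{V}}
\newcommand{\Ko}{\mathrm{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hgt}{ht}

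\title[Linear sections of spaces of volume polynomials]{Spaces of volume polynomials have arbitrary linear sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove a universality theorem for volume polynomials of nef divisors. For every closed subset of a cube there is an affine subspace that meets the projective space of Lorentzian cubics in a copy of the cube, and the space of volume polynomials in exactly the given subset. This holds in every characteristic, and the number of variables depends only on the dimension of the cube. Hence the intersection numbers of nef divisors on threefolds are not described by any finite system of inequalities. The proof combines the differentiability of volumes of divisors with a family of self-similar zonoids.
\end{abstract}

\section{Introduction}
The theory of Lorentzian polynomials \cite{BH} is modelled on the volume polynomials of convex bodies and of nef divisors on projective varieties. These are Lorentzian because of the Alexandrov--Fenchel and Khovanskii--Teissier inequalities. The search for all remaining relations between their coefficients goes back to Heine \cite{He} and Shephard \cite{Sh}, see the survey \cite{H2}. This paper is about the way in which volume polynomials sit inside the space of Lorentzian polynomials.

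The projective space $\PP\Lor_n^d$ of Lorentzian polynomials of degree $d$ in $n$ variables is semialgebraic. Br\"and\'en \cite{Br} proved that it is homeomorphic to a closed ball, and Baker, Huh, Kummer and Lorscheid \cite{BHKL} determined the topology of its strata. See \cite{DS} for related spaces. Let $\PP\Vo_n^d \subseteq \PP\Lor_n^d$ be the space of limits of volume polynomials of nef divisors. The two spaces agree when $n=2$ \cite{Sh} and when $d=2$ \cite{HHMWW}, but Huh \cite[Example~14]{H1} found a Lorentzian cubic that is not in $\PP\Vo_3^3$. Further inequalities for volume polynomials appear in \cite{HMWX,Ze}. The difficulty of even conjecturing a description of the cubic ones is pointed out in \cite{HHMWW}, and the question of semialgebraicity was raised for mixed areas in \cite{AS}.

We prove that from degree three on, the inclusion $\PP\Vo_n^d \subseteq \PP\Lor_n^d$ is as complicated as it can be. Let $d \geq 3$, and let $n$ be sufficiently large in terms of $m$. Then for \emph{every} closed set $\Sigma \subseteq [0,1]^m$ there is an affine subspace $\A$ and a homeomorphism of pairs
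$$
\big(\A \cap \PP\Lor_n^d,\ \A \cap \PP\Vo_n^d\big) \cong \big([0,1]^m,\ \Sigma\big),
$$
given by an affine map (Theorem~\ref{main}). This is a universality theorem in the spirit of Mn\"ev \cite{Mn}, except that arbitrary compact sets take the place of semialgebraic sets. In particular $\PP\Vo_n^d$ is not semialgebraic (Theorem~\ref{wild}). The same subspace works over all algebraically closed fields, and for convex bodies.

The main difficulty is that $\PP\Vo_n^d$ is a closure. Its points are limits along varieties of unbounded complexity, on which no fibration or other exact structure need exist. In Section~\ref{surfaces} we prove that one piece of structure survives. If a family of divisors on a threefold has nearly the intersection numbers of a family of planar convex bodies, then approximate nefness passes from one transversal surface to any other, with uniform constants (Proposition~\ref{transfer}). In Section~\ref{zonoids} we use this repeatedly to magnify a self-similar zonoid. As a result, finitely many intersection numbers enforce infinitely many prescribed inequalities (Theorem~\ref{engine}). The universality theorem is deduced in Section~\ref{sections}.

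Section~\ref{inequalities} uses the same estimate to show that the validity of polynomial inequalities between intersection numbers of nef divisors is undecidable. We end with some open problems.

\section{Volume polynomials and nef classes on surfaces}\label{surfaces}
Let $\mathrm{H}_n^d$ be the space of real forms of degree $d$ in $w_1,\ldots,w_n$, and let $|f|$ be the Euclidean norm of the coefficients of $f$. By \cite[Theorem~2.25]{BH}, a form of degree $d\geq 2$ lies in the cone $\Lor_n^d$ of \emph{Lorentzian} polynomials if and only if its coefficients are nonnegative, its support is $\mathrm{M}$-convex, and all its partial derivatives of order $d-2$ have at most one positive eigenvalue.

Let $\Ko_n^d$ be the set of polynomials $d!\vol(w_1K_1+\cdots+w_nK_n)$, where the $K_i$ are convex bodies in $\RR^d$, possibly with empty interior. For an algebraically closed field $\FF$, let $\Vo_n^d(\FF)$ be the closure of the set of polynomials
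$$
(w_1D_1+\cdots+w_nD_n)^d,
$$
where the $D_i$ are nef $\RR$-divisors on a $d$-dimensional integral projective variety over $\FF$. One obtains the same closure from ample $\QQ$-divisors. Let $\Vo_n^d$ be the closure of the union of all $\Vo_n^d(\FF)$. Then
\begin{equation}\label{chain}
\Ko_n^d \subseteq \Vo_n^d(\FF) \subseteq \Vo_n^d \subseteq \Lor_n^d,
\end{equation}
by \cite[Section~5.4]{Fu} and \cite[Theorem~4.6]{BH}. The projectivization of each of these cones is identified with its intersection with the affine space $\mathrm{E}_n^d=\{f \mid f(\one)=1\}$, where $\one=(1,\ldots,1)$.

The cones are closed under setting a variable to zero and under adding an unused variable. For $d>3$, the maps
\begin{equation}\label{degree}
f \mapsto w_0^{d-3}f \ \ \ \mbox{ and } \ \ \ f \mapsto \frac 1 {(d-3)!}\,\partial_0^{d-3}f\big|_{w_0=0}
\end{equation}
allow us to reduce to cubics. Both preserve the Lorentzian property \cite{BH}. The first maps $\Ko_n^3$ into $\Ko_{n+1}^d$, as is seen by adding a cube in a complementary subspace. The second is a left inverse of the first, and it maps $\Vo_{n+1}^d$ into $\Vo_n^3$ by Bertini's theorem.

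We need the following facts, valid in all characteristics, about a projective variety $X$ of dimension $d$. The volume is a continuous function on $N^1(X)_\RR$. It is positive exactly on the big cone, and equals $\alpha^d$ if $\alpha$ is nef \cite{La}. By \cite[Theorem~A]{BFJ} and \cite[Sections~4 and 5]{Cu}, it is continuously differentiable on the big cone, and for $\alpha$ big and $B$ nef,
\begin{equation}\label{derivative}
\frac{\mathrm{d}}{\mathrm{d}t}\Big|_{t=0}\vol(\alpha+tB)= d\,\langle \alpha^{d-1}\rangle\cdot B, \ \ \ \ \ \langle \alpha^{d-1}\rangle\cdot B= \sup P^{d-1}\cdot \pi^*B.
\end{equation}
The supremum is over all projective birational morphisms $\pi : X' \to X$ and all nef classes $P=\pi^*\alpha-E$, where $E$ is an effective $\QQ$-Cartier divisor. We omit $\pi^*$ from intersection products. For nef classes on a threefold we also have the Khovanskii--Teissier inequality \cite[Section~1.6]{La},
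\begin{equation}\label{KT}
(P^2\cdot B)(Q^2\cdot B) \leq (P\cdot Q\cdot B)^2.
\end{equation}

\begin{lemma}\label{restrict}
Let $D_1,\ldots,D_n$ and $G$ be ample $\QQ$-divisors on a projective threefold $X$ over an uncountable algebraically closed field. There is a smooth projective surface $S$, a morphism $S \to X$ and a positive integer $l$ with the following properties. Denote pullback by $\alpha \mapsto \alpha_S$, and divide all intersection numbers and volumes on $S$ by $l$.
\begin{enumerate}
\item $\alpha_S\cdot \alpha'_S=\alpha\cdot\alpha'\cdot G$ for all classes $\alpha$ and $\alpha'$.
\item If $\alpha$ is a big class in the span of the $D_i$, and $A,B$ are nonzero nonnegative combinations of the $D_i$, then $\alpha_S$ is big and
$$
(\langle\alpha^2\rangle\cdot B)(A\cdot B\cdot G) \leq 2\,(\alpha\cdot A\cdot B)(\langle \alpha_S\rangle\cdot B_S).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
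Let $lG$ be very ample, and let $S$ be a resolution of a very general member $Y$ of $|lG|$. Then (1) holds. By convexity and continuity it suffices to prove (2) for rational $\alpha$ and $B$. For each such pair, write $\alpha$ as an ample plus an effective divisor, and fix a sequence of pairs $(\pi,E)$ approaching the supremum in \eqref{derivative}. These are countably many choices, and we make them before choosing $Y$. We may thus assume that $\alpha_S$ is big, and that each $\pi^*Y$ is an integral surface which is birational to $Y$ and not contained in the support of $E$. Restrict $P=\pi^*\alpha-E$ to a smooth surface dominating $\pi^*Y$ and $S$. This gives $P\cdot B\cdot G \leq \langle\alpha_S\rangle\cdot B_S$.

Now apply \eqref{KT} to $Q=(P\cdot B\cdot G)A+(P\cdot A\cdot B)G$, keeping only the cross term of $Q^2\cdot B$. We get
$$
(P^2\cdot B)(A\cdot B\cdot G)\leq 2\,(P\cdot A\cdot B)(P\cdot B\cdot G).
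$$
Since $P\cdot A\cdot B \leq \alpha\cdot A\cdot B$, the lemma follows.
\end{proof}

Integrating \eqref{derivative} against a bound from \eqref{KT} is the method by which Diskant's inequality is proved in \cite{BFJ}. We use it twice. The first use gives a stable algebraic version of a fact about tangential bodies, see \cite[Section~7.6]{Sc}.

\begin{lemma}\label{seed}
Fix $c>0$. Let $J$ and $I$ be nef classes on a projective threefold such that $J^3$, $J^2\cdot I$ and $J\cdot I^2$ are all $c+O(\eps)$, where $\eps>0$ is small. Then $J-tI$ is big for some $t=1-O(\eps^{1/3})$.
\end{lemma}

\begin{proof}
Let $0\leq t\leq 1$, and suppose that $J-tI$ is big. By \eqref{derivative} and \eqref{KT},
$$
-\frac{\mathrm{d}}{\mathrm{d}t}\vol(J-tI) \leq 3\,\frac{\big((J-tI)\cdot J\cdot I\big)^2}{J^2\cdot I}=3c(1-t)^2+O(\eps).
$$
Hence $\vol(J-tI)\geq c(1-t)^3-O(\eps)$. By continuity the class stays big as long as the right hand side is positive.
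\end{proof}

Let $R$ be a nef class with $R^2>0$ on a smooth projective surface. By the Hodge index theorem,
$$
\|\alpha\|^2=2\,\frac{(\alpha\cdot R)^2}{R^2}-\alpha^2
$$
defines a Euclidean norm on numerical classes, and $|\alpha\cdot\alpha'|\leq \|\alpha\|\|\alpha'\|$. Let $\rho(\alpha)$ be the distance from $\alpha$ to the nef cone. The volume determines $\rho$ up to a bounded factor.

\begin{lemma}\label{defect}
Suppose $\alpha^2>0$ and $\alpha\cdot R>0$. Let $\kappa=(\alpha\cdot R)^2/(\alpha^2R^2)$ and $\Delta=\vol(\alpha)-\alpha^2$. Then
$$
\rho(\alpha)^2\leq 2\kappa\Delta \ \ \ \mbox{ and } \ \ \ \Delta\leq 2\kappa\rho(\alpha)^2.
$$
\end{lemma}

\begin{proof}
The class $\alpha$ is big, and by continuity we may assume that it is rational. Let $\alpha=P+N$ be its Zariski decomposition. Then $\Delta=-N^2=-N\cdot\alpha$, while $P^2\geq\alpha^2$ and $0<P\cdot R\leq \alpha\cdot R$. The Cauchy--Schwarz inequality in the negative definite space $P^\perp$ gives
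$$
(N\cdot R)^2\leq \Delta\left(\frac{(P\cdot R)^2}{P^2}-R^2\right)\leq \Delta(\kappa-1)R^2.
$$
Hence $\rho(\alpha)^2\leq\|N\|^2\leq 2\kappa\Delta$. If $Q$ is nef, then $\Delta\leq N\cdot(Q-\alpha)\leq (2\kappa\Delta)^{1/2}\|Q-\alpha\|$, which proves the second inequality.
\end{proof}

Fix a cubic $g\in \mathrm{H}_n^3$ with nonnegative coefficients, and write $g(u,u',u'')$ for the symmetric trilinear form with $g(u,u,u)=g(u)$. An \emph{$\eps$-realization} of $g$ is a projective threefold $X$ over an uncountable algebraically closed field, with ample $\QQ$-divisors $D_1,\ldots,D_n$, such that
$$
|D(w)^3-g(w)|\leq\eps, \ \ \ \mbox{ where } D(w)=w_1D_1+\cdots+w_nD_n.
$$
The norm here is that of $\mathrm{H}_n^3$. Extending the ground field does not change intersection numbers, so an $\eps$-realization exists whenever $\eps>\dist(g,\Vo_n^3)$. Below $\eps$ is small, and implied constants never depend on $\eps$ or on the realization.

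Let $S_i$ be the surface given by Lemma~\ref{restrict} for $G=D_i$. Fix $r\in\RR_{\geq 0}^n$. For the indices $i$ with $g(r,r,\ee_i)>0$, define the norm on $S_i$ by $R=D(r)_{S_i}$, and let
$$
\rho_i(u)=\rho\big(D(u)_{S_i}\big), \ \ \ u\in\RR^n.
$$
The function $\rho_i$ is subadditive and positively homogeneous, and it vanishes on $\RR_{\geq 0}^n$. If $u$ and $u'$ are bounded and $g(u-u',\,\cdot\,,\ee_i)=0$, then $\|D(u-u')_{S_i}\|^2=O(\eps)$, and therefore
\begin{equation}\label{kernel}
\rho_i(u)=\rho_i(u')+O(\eps^{1/2}).
\end{equation}

A coordinate subspace $U\subset\RR^n$ is \emph{planar} if $g$ vanishes on $U$. Indices $i$ and $j$ are \emph{transversal} to $U$ if the bilinear forms $g(\,\cdot\,,\,\cdot\,,\ee_i)$ and $g(\,\cdot\,,\,\cdot\,,\ee_j)$ are nonzero and proportional on $U$.

\begin{proposition}\label{transfer}
Let $U$ be planar, and let $i$ and $j$ be transversal to $U$. Suppose that $g(r,r,\ee_h)$, $g(u,u,\ee_h)$ and $g(u,r,\ee_h)$ are positive for $h=i,j$ and for all $u$ in a compact subset of $U$. Then, uniformly on this subset,
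$$
\rho_j(u)=O\big(\rho_i(u)+\eps^{1/4}\big).
$$
\end{proposition}

\begin{proof}
Let $q$ be the restriction of $g(\,\cdot\,,\,\cdot\,,\ee_j)$ to $U$. The restriction of $g(\,\cdot\,,\,\cdot\,,\ee_h)$ is $c_hq$, where $c_i>0$ and $c_j=1$. Write $u=u^+-u^-$, where $u^{\pm}\in U$ are bounded and have all their coordinates in $U$ at least one. Then $q(u^+,u^-)$ is bounded away from zero. Let
$$
A=D(u^+), \ \ \ B=D(u^-), \ \ \ \delta=\eps^{1/2}, \ \ \ \alpha(t)=A+\delta D_j-tB.
$$
We claim that for $h=i,j$ and $S=S_h$,
\begin{equation}\label{claim}
\frac{\vol(D(u)_{S})}{c_h}=\frac{\vol(\alpha(1))}{3\delta}+O(\delta).
\end{equation}

Since $U$ is planar, $\alpha(0)\cdot A\cdot B=\delta q(u^+,u^-)+O(\delta^2)$. Hence
$$
\chi:=\frac{c_h\,\alpha(0)\cdot A\cdot B}{\delta\, A\cdot B\cdot D_h}=1+O(\delta).
$$
Consider the continuous function
$$
\psi(t)=\frac{\vol(\alpha(t)_S)}{c_h}-\frac{\vol(\alpha(t))}{3\delta\chi}, \ \ \ t\geq 0.
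$$
While $\alpha(t)$ is big, Lemma~\ref{restrict} gives $\langle\alpha(t)^2\rangle\cdot B\leq 2\delta\chi c_h^{-1}\langle\alpha(t)_S\rangle\cdot B_S$, which says that $\psi'(t)\leq 0$. After that the second term of $\psi$ is zero and the first is nonincreasing. Also $\psi(t)=0$ for large $t$. Hence $0\leq\psi(1)\leq\psi(0)$. The class $\alpha(0)$ is ample, and
$$
\alpha(0)^2\cdot D_h=c_hq(u^+,u^+)+O(\delta), \ \ \ \ \alpha(0)^3=3\delta q(u^+,u^+)+O(\delta^2).
$$
Thus $\psi(0)=O(\delta)$, and so $\psi(1)=O(\delta)$. We may replace $\chi$ by $1$ in $\psi(1)$, because $\vol(\alpha(1))\leq\alpha(0)^3=O(\delta)$. By \eqref{derivative}, the derivative of the volume on $S$ in the direction $D_j$ is at most $2(A+D_j)\cdot D_j\cdot D_h=O(1)$ between $D(u)$ and $\alpha(1)=D(u)+\delta D_j$. This proves \eqref{claim}.

The right hand side of \eqref{claim} does not depend on $h$, and $D(u)_{S_h}^2=c_hq(u,u)+O(\eps)$. Hence the numbers $\Delta$ of Lemma~\ref{defect} on the two surfaces satisfy $\Delta_j=\Delta_i/c_i+O(\eps^{1/2})$. The numbers $\kappa$ are bounded by hypothesis, so the proposition follows from Lemma~\ref{defect}.
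\end{proof}

\section{Self-similar zonoids}\label{zonoids}
Fix integers $s\geq 1$ and $e\geq 2$. Let $\Pol$ be the space of real polynomials of degree at most $e$ in $k=(k_1,\ldots,k_s)$, and let $|x|_1$ be the sum of the absolute values of the coefficients of $x\in\Pol$. We write $x\geq 0$ if $x(k)\geq 0$ for all $k\in\NN^s$, where $\NN=\{0,1,\ldots\}$. We shall construct cubics $f_x$ that are volume polynomials exactly when $x\geq 0$.

Let $b=2^s+2$ and $\D=\{2,\ldots,b-1\}$, and fix a bijection $a\mapsto\bar a$ from $\D$ to $\{0,1\}^s$. For $a\in\D$ define
$$
T_a(y)=(y+a)/b \ \ \ \mbox{ and } \ \ \ (\sigma_ax)(k)=x(\bar a+2k).
$$
Then $|\sigma_ax|_1\leq 3^e|x|_1$. We let $T_a$ act on measures on $\RR$ by pushforward. For $y\in\ZZ[1/b]$, let $\ell(y)$ be the number of digits of $|y|$ in base $b$, without leading zeros in the integer part and without trailing zeros in the fractional part. Let
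$$
\omega=\sum_{y\in\ZZ[1/b]}b^{-3\ell(y)}\delta_y,
$$
and let $\beta$ be the restriction of $\omega$ to $\RR\setminus(0,1)$. At most $2(l+1)b^l$ points have $\ell(y)=l$, and they satisfy $|y|\leq b^l$. So $\omega$ has finite mass and finite first moment. Since $\ell(by-a)\leq\ell(y)+2$, we have
\begin{equation}\label{outside}
T_a\beta\geq b^{-6}\omega \ \ \ \mbox{ on } \RR\setminus T_a((0,1)).
\end{equation}

Let $\theta=b^{-3}3^{-e}$. To $x\in\Pol$ we associate the signed measure
$$
\mu_x=\sum_{l\geq 0}\ \sum_{a_1,\ldots,a_l\in\D}\theta^l\,(\sigma_{a_l}\cdots\sigma_{a_1}x)(0)\ \delta_{0.a_1\cdots a_l1},
$$
where $0.a_1\cdots a_l1$ is read in base $b$. Notice that
\begin{equation}\label{binary}
(\sigma_{a_l}\cdots\sigma_{a_1}x)(0)=x(\bar a_1+2\bar a_2+\cdots+2^{l-1}\bar a_l).
\end{equation}
Hence $\mu_x$ is a nonnegative measure if and only if $x\geq 0$. Moreover $|\mu_x|\leq b^3|x|_1\omega$, and the restriction of $\mu_x$ to $T_a((0,1))$ is $\theta T_a\mu_{\sigma_ax}$.

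Let $q(\mu,\nu)=\iint|y-y'|\,d\mu(y)\,d\nu(y')$. Choose a positive integer $\lambda$ so large that the measures $\xi_x=\mu_x+\lambda\beta$ satisfy
\begin{equation}\label{big}
q(\xi_x,\xi_x)>0, \ \ \ q(\xi_x,\beta)>0, \ \ \ q(T_a\xi_x,\beta)>0
\end{equation}
for all $a\in\D$ and $|x|_1\leq 1$. Let $\Lambda=b^{10}$ and $x_a=(\theta/\Lambda)\sigma_ax$, so that $|x_a|_1\leq|x|_1$.

\begin{lemma}\label{zoom}
If $|x|_1\leq 1$ and $a\in\D$, then the measure $\gamma_{a,x}=\Lambda T_a\xi_{x_a}-\xi_x$ is nonnegative.
\end{lemma}

\begin{proof}
On $T_a((0,1))$ both terms are equal to $\theta T_a\mu_{\sigma_ax}$. On the complement we have $\gamma_{a,x}\geq(\Lambda\lambda b^{-6}-\lambda-b^3)\omega\geq 0$, by \eqref{outside}.
\end{proof}

Let $\M$ be the finite set of nonnegative measures consisting of $\delta_0$, $\delta_1$, $\omega$ and $\beta$, and of $\mu_x+b^3\omega$ and $\gamma_{a,\pm x}$ for all monomials $x\in\Pol$ and all $a\in\D$. Its linear span $W$ contains all $\mu_x$. Since $\gamma_{a,x}$ is affine in $x$, it is a convex combination of elements of $\M$ when $|x|_1\leq 1$. Hence $W$ also contains $T_a\xi_{x_a}$.

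For a nonnegative atomic measure $\mu$ with finite mass and first moment, define two planar zonoids in $\RR^3$ by the Minkowski sums
$$
Z(\mu)=\sum_y\mu(\{y\})\,[0,(y,1,0)], \ \ \ \ Z'(\mu)=\sum_y\mu(\{y\})\,[0,(y,0,1)].
$$
Their support functions are linear in $\mu$, which extends $Z$ and $Z'$ to signed measures. Consider the following list of convex bodies:
\begin{itemize}
\item the zonoids $Z(\mu)$ and $Z'(\mu)$, for $\mu\in\M$;
\item the segments $G_0=[0,(0,1,-1)]$ and $G_a=[0,(a,b,-1)]$, for $a\in\D$;
\item the triangle $I=\conv\{0,(0,1,-1),(2/b,2,0)\}$ and the simplex $J=\conv(I\cup\{(0,1,0)\})$.
\end{itemize}
Let $n$ be the length of the list, and let $g\in\Ko_n^3$ be its volume polynomial. We identify each body in the list with the corresponding coordinate vector of $\RR^n$. The trilinear form $g$ is six times the mixed volume. In particular $g([0,v],[0,v'],K)$ is the width of $K$ with respect to the linear form $\det(v,v',\,\cdot\,)$.

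Let $U$ and $U'$ be the coordinate subspaces spanned by the bodies $Z(\mu)$ and $Z'(\mu)$, respectively. Choose a basis of $W$ that is contained in $\M$ and contains $\beta$. Define linear maps $z:W\to U$ and $z':W\to U'$ by sending each basis element $\mu$ to the coordinate vector of $Z(\mu)$ and of $Z'(\mu)$, respectively. Then $z(\mu)$ has the mixed volumes of $Z(\mu)$ for all $\mu\in W$, and similarly for $z'$.

\begin{lemma}\label{geometry}
The cubic $g$ has the following properties.
\begin{enumerate}
\item $U$ and $U'$ are planar, and $G_0,G_a$ are transversal to both, for each $a\in\D$. More precisely, $g(z(\mu),z(\nu),G_0)$, $g(z(\mu),z(\nu),G_a)$, $g(z'(\mu),z'(\nu),G_0)$ and $b^{-1}g(z'(\mu),z'(\nu),G_a)$ are all equal to $q(\mu,\nu)$.
\item $Z'(\mu)$ may be replaced by $Z(\mu)$ in any mixed volume involving $G_0$, and by $bZ(T_a\mu)$ in any mixed volume involving $G_a$.
\item $g(J,J,J)=g(J,J,I)=g(J,I,I)=2/b$.
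\item $g(z(\xi_x),J-I,G_0)=x(0)/b$ for all $x\in\Pol$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is a computation of determinants. Mixed volumes involving a segment depend only on the projections of the other bodies along it. So (2) follows from
$$
(y,0,1)+(0,1,-1)=(y,1,0), \ \ \ \ (y,0,1)+(a,b,-1)=b\,(T_ay,1,0).
$$
Since $I$ is a facet of $J$, we have $6\vol(t_1J+t_2I)=(2/b)((t_1+t_2)^3-t_2^3)$, which gives (3).

The linear form $\det((y,1,0),(0,1,-1),\,\cdot\,)$ takes the values $0$ and $2y-2/b$ on the vertices of $I$, and the value $y$ on the last vertex of $J$. The widths of $J$ and $I$ therefore differ by $\max(0,1/b-|y-1/b|)$. The only atom of $\xi_x$ in $(0,2/b)$ is $x(0)\delta_{1/b}$, and (4) follows.
\end{proof}

The next lemma is needed only for the statements about rationality and algorithms.

\begin{lemma}\label{rational}
The coefficients of $g$ are rational.
\end{lemma}

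\begin{proof}
A mixed volume of three rational polytopes is rational. For three zonoids in the list, $g$ is zero or a product of a number $q(\mu,\nu)$ and a total mass. For one or two zonoids it has the form
\begin{equation}\label{sum}
\sum_{y,y'}\varphi(y,y')\,\mu(\{y\})\,\nu(\{y'\}),
\end{equation}
where $\varphi$ is piecewise affine with rational coefficients and finitely many rational polyhedral pieces. Indeed, the cross product of two generating vectors is affine in $(y,y')$, and the mixed volume of two rational polytopes and $[0,v]$ is a rational piecewise linear function of $v$. It thus suffices to prove that the absolutely convergent sums \eqref{sum} are rational. We allow $\varphi$ to be discontinuous. Then restrictions and the maps $T_a$ can be absorbed in $\varphi$, and we may assume that each of $\mu$ and $\nu$ is $\omega$ or $\mu_x$ for a monomial $x$.

Encode $(y,y')\in\ZZ[1/b]^2$ as a word consisting of the two signs and the columns of digits, aligned at a marked radix point, with no leading or trailing zero columns. The codes form a regular language. So do the codes of the points in a rational half-plane, since a linear inequality can be checked with a bounded carry. The functions $y$, $y'$, $\mu(\{y\})$ and $\nu(\{y'\})$ are computed by products of rational matrices indexed by the letters, that is, they are recognizable series over $\QQ$. Recognizable series include the indicators of regular languages, and are closed under sums and Hadamard products \cite{BR}. Hence the summand of \eqref{sum} is recognizable. If $c_l$ is its sum over the codes of length $l$, then $\sum_lc_lt^l$ is a rational function over $\QQ$. By Abel's theorem, \eqref{sum} is the value of this function at $t=1$.
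\end{proof}

For $x\in\Pol$, define the cubic
$$
f_x(w,t)=g\big(w+t\,z(\mu_x)\big)\in\mathrm{H}_{n+1}^3.
$$
The measures in $\M$ have rational weights, so $x\mapsto z(\mu_x)$ is a rational linear map. Hence $x\mapsto f_x$ is a polynomial map with rational coefficients.

\begin{theorem}\label{engine}
If $x\geq 0$, then $f_x\in\Ko_{n+1}^3$. Conversely, there is a constant $c$, depending only on $s$ and $e$, such that
$$
x(k)\geq-c\,(1+|x|_1)(1+|k|)^c\,\dist(f_x,\Vo_{n+1}^3)^{1/4}
$$
for all $x\in\Pol$ and $k\in\NN^s$. In particular, $f_x\in\Vo_{n+1}^3$ if and only if $x\geq 0$.
\end{theorem}

\begin{proof}
If $x\geq 0$, then $Z(\mu_x)$ is a convex body, and $f_x$ is the volume polynomial of the list with this body added.

For the converse we may assume $|x|_1\leq 1$. Indeed, dividing $t$ by $1+|x|_1$ divides $x$ by the same number, preserves $\Vo_{n+1}^3$ and does not increase distances. Let $\eps>\dist(f_x,\Vo_{n+1}^3)$. We may assume that $\eps$ is small, since the bound is trivial otherwise. Take an $\eps$-realization of $f_x$. Its first $n$ divisors form an $\eps$-realization of $g$. Let $r=z(\beta)$, and write $S_a$ and $\rho_a$ for the surface and the distance associated with $G_a$, where $a\in\D\cup\{0\}$.

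On $S_0$, the difference between the last divisor and $D(z(\mu_x))$ has square $O(\eps)$ and intersection $O(\eps)$ with $R$. The last divisor is ample, and so is $D(z(\beta))$. Hence
\begin{equation}\label{start}
\rho_0(z(\xi_x))=O(\eps^{1/2}).
\end{equation}

We claim that there is a constant $C$ such that
\begin{equation}\label{step}
\rho_0(z(\xi_{v_a}))\leq C\big(\rho_0(z(\xi_v))+\eps^{1/4}\big)
\end{equation}
for all $a\in\D$ and all $v\in\Pol$ with $|v|_1\leq 1$. By \eqref{kernel} we have $\rho_a(z(\mu))=O(\eps^{1/2})$ for $\mu\in\M$, and hence also for $\mu=\gamma_{a,v}$. Now
\begin{align*}
\rho_a(z(\xi_v))&=O\big(\rho_0(z(\xi_v))+\eps^{1/4}\big),\\
\Lambda\,\rho_a(z(T_a\xi_{v_a}))&\leq\rho_a(z(\xi_v))+O(\eps^{1/2}),\\
\rho_a(z'(\xi_{v_a}))&=b\,\rho_a(z(T_a\xi_{v_a}))+O(\eps^{1/2}),\\
\rho_0(z'(\xi_{v_a}))&=O\big(\rho_a(z'(\xi_{v_a}))+\eps^{1/4}\big),\\
\rho_0(z(\xi_{v_a}))&=\rho_0(z'(\xi_{v_a}))+O(\eps^{1/2}).
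\end{align*}
The first and fourth lines are Proposition~\ref{transfer} for $U$ and $U'$. Its hypotheses hold by \eqref{big} and Lemma~\ref{geometry}~(1)--(2). The second line follows from $\Lambda T_a\xi_{v_a}=\xi_v+\gamma_{a,v}$. The third and fifth follow from \eqref{kernel} and Lemma~\ref{geometry}~(2). This proves \eqref{step}.

Write $k=\bar a_1+2\bar a_2+\cdots+2^{l-1}\bar a_l$ with $l\leq 1+\log_2(1+|k|)$, and let $v=(\theta/\Lambda)^l\sigma_{a_l}\cdots\sigma_{a_1}x$. By \eqref{start} and \eqref{step},
$$
\rho_0(z(\xi_v))=O\big((C+1)^{l}\,\eps^{1/4}\big).
$$
By Lemmas~\ref{seed} and \ref{geometry}~(3), the class $E=D(J-\tau I)$ is big for some $\tau=1-O(\eps^{1/3})$. Its pullback to $S_0$ is big by Lemma~\ref{restrict}, so it meets all nef classes nonnegatively. It also has bounded norm. Using Lemma~\ref{geometry}~(4), we get
$$
\frac{v(0)}b+O(\eps^{1/3})=D(z(\xi_v))_{S_0}\cdot E_{S_0}\geq-\|E_{S_0}\|\,\rho_0(z(\xi_v)).
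$$
Finally $v(0)=(\theta/\Lambda)^lx(k)$ by \eqref{binary}. The bound follows on letting $\eps$ decrease to $\dist(f_x,\Vo_{n+1}^3)$.
\end{proof}

\section{Sections of spaces of volume polynomials}\label{sections}
Three steps remain. We encode a closed set by polynomials that are nonnegative on $\NN^s$, we make the resulting cubics Lorentzian, and we replace the curved family of cubics by an affine one.

A closed subset of $\RR^m$ is \emph{effectively closed} if its complement is the union of a recursively enumerable family of open balls with rational centers and radii. We use the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Ma}: every recursively enumerable set of integer vectors is the set of values of the parameters for which some fixed integer polynomial has a zero in natural numbers.

\begin{lemma}\label{encode}
For each $m$ there are integers $s_0$ and $e_0$ with the following property. For each closed set $\Sigma\subseteq\RR^m$ there are real polynomials $x^{(0)},\ldots,x^{(m+1)}$, of degree at most $e_0$ in $s_0$ variables, such that
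$$
\Sigma=\Big\{p\in\RR^m \ \Big| \ x^{(0)}+\sum_{i=1}^mp_ix^{(i)}+|p|^2x^{(m+1)}\geq 0 \mbox{ on } \NN^{s_0}\Big\}.
$$
If $\Sigma$ is effectively closed, then the coefficients may be taken to be integers.
\end{lemma}

\begin{proof}
We first put all closed sets in one family. Enumerate the rational open balls in $\RR^m$ as $B_1,B_2,\ldots$, and let $N_2,N_3,\ldots$ be a standard enumeration of the recursively enumerable sets of positive integers. Let $\Omega\subset\RR^m\times\RR$ be the union of the sets
$$
B_j\times\big(i-\tfrac12,\,i+\tfrac12\big), \ \ j\in N_i, \ \ \ \mbox{ and } \ \ \ B_j\times\big(\zeta+\tfrac32\cdot 3^{-j},\,\zeta+\tfrac72\cdot 3^{-j}\big),
$$
where in the second family $j\geq 1$ and $\zeta=\sum_{i<j}\zeta_i3^{-i}$ with $\zeta_i\in\{0,2\}$. For any set $N$ of positive integers, the slice of $\Omega$ at $\eta=\sum_{j\in N}2\cdot 3^{-j}$ is $\bigcup_{j\in N}B_j$. The slice at an integer $i\geq 2$ is $\bigcup_{j\in N_i}B_j$. Hence $\Sigma=\{p\mid(p,\eta)\notin\Omega\}$ for some real $\eta$, which may be taken to be an integer if $\Sigma$ is effectively closed.

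The set $\Omega$ is a union of balls $\{v \mid |cv-a|<h\}$, where $(a,c,h)$ runs through a recursively enumerable subset of $\ZZ^{m+1}\times\ZZ_{>0}^2$. Let $\Theta(a,c,h,k')$ be an integer polynomial that has a zero in natural numbers $k'$ exactly for these triples. Write $a$ as a difference of two vectors of natural numbers. Then
$$
|c\,(p,\eta)-a|^2-h^2+h^2\,\Theta(a,c,h,k')^2
$$
is a polynomial in natural number variables, and it is affine in $(p,|p|^2)$. It takes a negative value if and only if $(p,\eta)\in\Omega$. The polynomial $\Theta$ depends only on $m$.
\end{proof}

In the next lemma we use the notation of Section~\ref{zonoids}.

\begin{lemma}\label{lorentz}
There is an integer $j\geq 1$ such that $x^*=(k_1-j)^2$ has the following property. Let $x$ range over a bounded subset of $\Pol$, and let $C$ be sufficiently large. Then
$$
g\big(w+t_0\,z(\mu_{x+Cx^*})+t_1z(\nu_1)+\cdots+t_lz(\nu_l)\big)
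$$
is Lorentzian for all nonnegative measures $\nu_1,\ldots,\nu_l\in W$.
\end{lemma}

\begin{proof}
Let $\hgt(K)$ be the width of $K$ in the third coordinate. It extends to a linear form on $\RR^n$, whose kernel is a hyperplane $H$. Let $Q_y$ be the quadratic form on $H$ given by six times the mixed volume with $[0,(y,1,0)]$. This is a mixed area of projections, and $\hgt$ is proportional to the mixed area with a fixed segment. The mixed area form has only one positive eigenvalue, and a segment is isotropic but not in the kernel. Hence $Q_y$ is negative semidefinite.

Let $H_0$ be the intersection of the kernels of the forms $Q_y$ over all points $y=0.a_1\cdots a_l1$. Finitely many of these points already give the intersection $H_0$. By \eqref{binary} we may choose $j$ so that the nonnegative measure $\mu_{x^*}$ has atoms at all of these finitely many points. On $H$ we have $g(z(\mu_x),\,\cdot\,,\,\cdot\,)=\sum_y\mu_x(\{y\})Q_y$. This form has $H_0$ in its kernel for all $x$, and for $x=x^*$ it is negative definite on $H/H_0$. So for large $C$ the form $g(z(\mu_{x+Cx^*}),\,\cdot\,,\,\cdot\,)$ is negative semidefinite on $H$, and it has at most one positive eigenvalue on $\RR^n$. The same is then true of the derivative of our cubic with respect to $t_0$. All other variables correspond to convex bodies, and their derivatives have at most one positive eigenvalue by the Alexandrov--Fenchel inequality.

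The body $Z(\mu_{x^*})$ is two-dimensional, so a fixed multiple of it contains a translate of $Z(|\mu_x|)$. By monotonicity of mixed volumes there is a constant $c$ such that
$$
|g(z(\mu_x),K,K')|\leq c\,g(z(\mu_{x^*}),K,K')
$$
for all convex bodies $K$ and $K'$. Moreover $g(z(\mu),z(\mu),K)=q(\mu,\mu)\hgt(K)$, and $g$ vanishes on $U$. So for large $C$ our cubic has nonnegative coefficients, and the same support as for $x=0$. For $x=0$ it is a volume polynomial, so this support is $\mathrm{M}$-convex.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
For each $m\geq 1$ there is an integer $n_0$ with the following property. Let $d\geq 3$ and $n\geq n_0$, and let $\Sigma$ be any closed subset of $[0,1]^m$. Then there is an affine subspace $\A\subset\mathrm{E}_n^d$ and an affine map $\pi:\A\to\RR^m$ such that
\begin{enumerate}
\item $\pi$ maps $\A\cap\PP\Lor_n^d$ homeomorphically onto $[0,1]^m$, with a polynomial inverse, and
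\item $\A\cap\PP\Vo_n^d=\A\cap\PP\Vo_n^d(\FF)=\A\cap\PP\Ko_n^d$ for every algebraically closed field $\FF$, and $\pi$ maps this set onto $\Sigma$.
\end{enumerate}
If $\Sigma$ is effectively closed, then $\A$ and $\pi$ may be defined over $\QQ$.
\end{theorem}

\begin{proof}
By \eqref{degree} it suffices to treat $d=3$, with a number of variables that depends only on $m$. Use the construction of Section~\ref{zonoids} with $s=s_0+1$ and $e=e_0+2$. In this proof $n$ is the number of variables of $g$. Regard the polynomials of Lemma~\ref{encode} as polynomials in $k_2,\ldots,k_s$. For $y\in\RR^{m+1}$ and $p\in\RR^m$ let
$$
x_y=k_1\Big(x^{(0)}+\sum_{i=1}^{m+1}y_ix^{(i)}\Big)+Cx^* \ \ \ \mbox{ and } \ \ \ y(p)=(p,|p|^2).
$$
Here $C$ is a positive integer so large that Lemma~\ref{lorentz} applies to $x_{y(p)}$ for all $p\in[0,1]^m$. By setting $k_1=j$, we see that $x_{y(p)}\geq 0$ if and only if $p\in\Sigma$.

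Consider the following measures in $W$, which are affine functions of $y$:
\begin{gather*}
\nu_0=\mu_{x_y}, \ \ \ \ \nu_i=\delta_0+y_i\delta_1, \ \ \ \ \nu_i'=y_i\delta_0+\delta_1 \ \ \ (1\leq i\leq m+1),\\
\nu_i''=\delta_0+(1-y_i)\delta_1 \ \ \ (1\leq i\leq m).
\end{gather*}
Add one more measure, equal to $C'\omega$ minus the sum of all of these. We take the integer $C'$ so large that this measure is nonnegative for $y=y(p)$ and $p\in[0,1]^m$. Introduce a new variable $t_\nu$ for each of the measures, and let
$$
h_y(w,t)=g\Big(w+\sum_\nu t_\nu\,z(\nu)\Big).
$$
For $p\in[0,1]^m$ all the measures except possibly $\nu_0$ are nonnegative, so $h_{y(p)}$ is Lorentzian by Lemma~\ref{lorentz}. If $p\in\Sigma$, then $\nu_0$ is nonnegative too, and $h_{y(p)}$ is a volume polynomial of convex bodies. Conversely, if $h_{y(p)}$ is a limit of volume polynomials, then so is its specialization $f_{x_{y(p)}}$. Then $p\in\Sigma$ by Theorem~\ref{engine}.

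Since $g$ vanishes on $U$, the coefficients of $h_y$ have degree at most two in $y$. Replace each monomial $y_iy_{i'}$ by the entry $Y_{ii'}$ of a symmetric matrix $Y$. This gives a cubic $h_{y,Y}$ that is affine in $(y,Y)$. Let
$$
\A=\{h_{y,Y}\mid y_{m+1}=Y_{11}+\cdots+Y_{mm}\}.
$$
The measures sum to $C'\omega$, so all elements of $\A$ take the same positive value at $\one$. After dividing by this value we may regard $\A$ as a subspace of the affine hyperplane $f(\one)=1$.

Let $Q$ be the bilinear form $h_{y,Y}(\,\cdot\,,\,\cdot\,,G_0)$, and let $\ee_i,\ee_i',\ee_i''$ be the coordinate vectors of the variables that belong to $\nu_i,\nu_i',\nu_i''$. By Lemma~\ref{geometry}~(1),
\begin{equation}\label{entries}
Q(\ee_i,\ee_i)=2y_i, \ \ \ \ Q(\ee_i'',\ee_i'')=2(1-y_i), \ \ \ \ Q(\ee_i,\ee_{i'}')=1+Y_{ii'}.
\end{equation}
Hence $\pi(h_{y,Y})=(y_1,\ldots,y_m)$ is a well defined affine map on $\A$.

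It remains to show that every Lorentzian element $h_{y,Y}$ of $\A$ is of the form $h_{y(p)}$ with $p\in[0,1]^m$. The cubics $h_{y,Y}$ and $h_y$ have the same terms of degree at most one in $t$. So the vector $u_i=\ee_i-z(\nu_i)$ is $Q$-orthogonal to $\RR^n$, and
$$
Q(u_i,u_i)=2y_i-q(\nu_i,\nu_i)=0.
$$
The form $Q$ has at most one positive eigenvalue, and it is positive on $z(\beta)\in\RR^n$. Hence $u_i$ lies in the kernel of $Q$. It follows that
$$
1+Y_{ii'}=Q(z(\nu_i),\ee_{i'}')=q(\nu_i,\nu_{i'}')=1+y_iy_{i'}
$$
for all $i$ and $i'$. Thus $h_{y,Y}=h_y$, and the equation of $\A$ says that $y=y(p)$ for $p=(y_1,\ldots,y_m)$. Since the coefficients are nonnegative, \eqref{entries} gives $p\in[0,1]^m$.

Together with \eqref{chain} this proves (1) and (2). The last assertion follows from Lemmas~\ref{rational} and \ref{encode}.
\end{proof}

A compact metrizable space of covering dimension $l$ embeds in $[0,1]^{2l+1}$, by the Menger--N\"obeling theorem. Also, a set that is definable in an o-minimal expansion of the real field meets each affine subspace in finitely many connected components. Theorem~\ref{main} therefore has the following consequence.

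\begin{theorem}\label{wild}
Let $d\geq 3$, and let $\FF$ be an algebraically closed field. Every compact metrizable space of dimension at most $l$ is homeomorphic to a linear section of $\PP\Vo_n^d(\FF)$, for all $n$ that are sufficiently large in terms of $l$. In particular, for large $n$ the cone $\Vo_n^d(\FF)$ is not semialgebraic, nor definable in any o-minimal expansion of the real field.
\end{theorem}

\section{Inequalities between intersection numbers}\label{inequalities}
Theorem~\ref{wild} rules out a finite complete list of inequalities, even one with auxiliary variables or exponential functions. One might still hope to test inequalities one at a time. The estimate in Theorem~\ref{engine} rules this out as well. The reduction from Hilbert's tenth problem by a penalty term follows the pattern used by Hatami and Norine \cite{HN} for graph densities.

\begin{theorem}\label{undecidable}
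There is an integer $n_0$ such that the following problem is undecidable for all $d\geq 3$, all $n\geq n_0$ and every algebraically closed field $\FF$. Given a homogeneous polynomial $\Psi$ with integer coefficients in the intersection numbers $D_{i_1}\cdots D_{i_d}$, decide whether $\Psi\geq 0$ for all nef divisors $D_1,\ldots,D_n$ on all $d$-dimensional projective varieties over $\FF$.
\end{theorem}

\begin{proof}
The question is whether $\Psi\geq 0$ on $\Vo_n^d(\FF)$, and by \eqref{degree} we may assume $d=3$. There is an $m$ for which it is undecidable whether an integer polynomial $\Theta$ in $m$ variables has an integer zero \cite{Ma}. Use the construction of Section~\ref{zonoids} with $s=3m$ and $e=3$, and write $\Vo$ and $\Ko$ for the cones of cubics in the variables of $f_x$. For $p\in\RR^m$ let
$$
x_p(k,k',k'')=\sum_{i=1}^mk_i''\,(p_i-k_i+k_i')(p_i-k_i+k_i'-1).
$$
If $p\in\ZZ^m$, then $x_p\geq 0$. In general, choosing $k''=\ee_i$ and $k_i-k_i'=\lfloor p_i\rfloor$ gives a value that is at most $-\dist(p_i,\ZZ)/2$. By Theorem~\ref{engine} there is a fixed integer $c$ such that
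\begin{equation}\label{near}
\dist(p,\ZZ^m)\leq c\,(1+|p|^2)^c\,|f-f_{x_p}|^{1/4} \ \ \ \mbox{ for all } p\in\RR^m \mbox{ and } f\in\Vo.
\end{equation}

The coefficient of $t$ in $f_x$ is a rational linear function of $x$, and this function is injective. Indeed, if it vanishes, then $f_x=f_{-x}=g$, so that $x\geq 0$ and $-x\geq 0$ by Theorem~\ref{engine}. Hence there is a rational affine map $f\mapsto p(f)$ with $p(f_{x_p})=p$ for all $p$.

Given $\Theta$, define
$$
\Phi(f)=4\,\Theta(p)^2-1+M(1+|p|^2)^M\,|f-f_{x_p}|^2, \ \ \ \mbox{ where } p=p(f).
$$
By \eqref{near} and the mean value theorem, we can compute from $\Theta$ a positive integer $M$ with the following property. If $f\in\Vo$ and the last term of $\Phi(f)$ is less than one, then $\Theta(p)$ is within $1/2$ of the value of $\Theta$ at a nearest integer point. So if $\Theta$ has no integer zero, then $\Phi\geq 0$ on $\Vo$. If $\Theta$ has an integer zero $p$, then $f_{x_p}\in\Ko$ and $\Phi(f_{x_p})=-1$.

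Finally let $h(f)=(b/2)f(J,J,J)$. This is nonnegative on the cone $\Vo$ and equal to one on all $f_x$. For $N>\deg\Phi$, the homogeneous polynomial $\Psi(f)=h(f)^N\Phi(f/h(f))$ vanishes where $h$ does. By \eqref{chain}, it is nonnegative on $\Vo(\FF)$ if and only if $\Theta$ has no integer zero. Clearing denominators finishes the proof.
\end{proof}

\section{Discussion}
The bound $d\geq 3$ in Theorems~\ref{main} and \ref{undecidable} is sharp. Indeed $\Vo_n^2(\FF)=\Lor_n^2$ by \cite[Corollary~6.11]{HHMWW}, and this cone is semialgebraic over $\QQ$. We have made no attempt to keep the number of variables small, and our method says nothing about the first case in which volume polynomials and Lorentzian polynomials differ.

\begin{question}
Is $\Vo_3^3(\FF)$ semialgebraic?
\end{question}

The polynomials in Theorem~\ref{main} have vanishing coefficients and degenerate Hessians, so they lie on the boundary of the ball $\PP\Lor_n^d$. The degeneracies are what make Proposition~\ref{transfer} applicable.

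\begin{question}
Can every compact subset of $\RR^m$ be obtained as a linear section of some $\PP\Vo_n^d$ that lies in the interior of $\PP\Lor_n^d$?
\end{question}

The subspaces $\A$ are not coordinate subspaces. The Lorentzian polynomials with a fixed support form a manifold with boundary \cite{BHKL}, and one may ask what happens to these strata for volume polynomials.

\begin{question}
Is there a matroid $\mathrm{M}$ such that the space of polynomials in $\PP\Vo_n^d(\FF)$ whose support is the set of bases of $\mathrm{M}$ has infinitely many connected components?
\end{question}

Projectivity entered the proof through \eqref{derivative} and through the surfaces of Lemma~\ref{restrict}. A compact K\"ahler threefold need not contain any surface.

\begin{question}
Does Theorem~\ref{main} hold for limits of volume polynomials of nef classes on compact K\"ahler manifolds?
\end{question}

\end{document}
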